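\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Metrics with orthogonal coordinates]{Existence of metrics with orthogonal coordinates on every smooth manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gauduchon and Moroianu showed that the canonical metrics of the complex and quaternionic projective spaces cannot be diagonalized by local coordinates, and asked whether the topology of a manifold can prevent it from carrying any locally diagonal metric. We prove that it cannot: every smooth manifold, of any dimension, carries a complete Riemannian metric which has orthogonal coordinates near each point. The proof combines a construction in pseudo-Euclidean spaces with the Hermitian $K$-theory of the real numbers.
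\end{abstract}
\maketitle

\section{Introduction}

Local coordinates on a Riemannian manifold are called {\em orthogonal} when the metric is diagonal in them. A metric {\em has orthogonal coordinates} when such charts cover the manifold, cf.\ Definition \ref{defi-ortho}.

Orthogonal systems have been studied since Lam\'e, Ribaucour and Darboux \cite{dar}, and they are the natural setting for separation of variables. They exist on every surface and, by a theorem of Dennis DeTurck and Deane Yang \cite{dy}, on every Riemannian $3$-manifold. From dimension $4$ on, the equations are overdetermined and impose conditions on the curvature; see \cite{dy}, \cite{tod}, \cite{gv}. Paul Gauduchon and Andrei Moroianu \cite{gm} proved that the canonical metrics of $\mathbb{CP}^m$ and $\mathbb{HP}^m$, $m\ge2$, have no orthogonal coordinates. David Johnson \cite{joh} obtained the same conclusion for the self-dual and the Ricci-flat K\"ahler surfaces which are not conformally flat, and Bolsinov, Dullin, Matveev and Nikolayevsky \cite{bdmn} for all rank one symmetric spaces of non-constant curvature.

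These results concern particular metrics. The first open question of \cite{gm} asks whether the underlying manifold can itself be an obstruction. There were reasons to expect so. Two metrics with orthogonal coordinates cannot in general be patched together, unless they are diagonal in the same coordinates. Moreover, the classical examples, namely conformally flat metrics and Euclidean submanifolds parametrized by curvature lines, have vanishing Pontryagin forms. The purpose of this paper is to show that there is nevertheless no obstruction at all.

\begin{theorem}\label{main}
Every smooth manifold carries a complete smooth Riemannian metric with orthogonal coordinates.
\end{theorem}

No assumption is made on the dimension, compactness, orientability or characteristic classes. In particular $\mathbb{CP}^m$ and $\mathbb{HP}^m$ carry such metrics. On a closed manifold, these metrics are even dense in $L^p$ for all finite $p$, cf.\ Corollary \ref{cor-dense}.

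The idea of the proof is the following. A metric with orthogonal coordinates extends over a cell if, near the boundary, it is diagonal in the same coordinates as some {\em flat} metric: one interpolates between the two and fills in with a flat piece. To continue over the cells of higher dimension one needs many such flat metrics at once. They are supplied by an object which we call a {\em front}. It is a family of affine isotropic subspaces of a pseudo-Euclidean space, all of whose sections induce simultaneously diagonal metrics, and among these sections there are many flat ones. The ambient space of the front has to vary from cell to cell, and Hermitian $K$-theory shows that these spaces can be chosen compatibly with any given tangent bundle.

Sections \ref{sortho} and \ref{shaef} reduce Theorem \ref{main} to a statement on Haefliger structures. They rely on the immersion theorems of Hirsch and Gromov--Phillips. Section \ref{squad} provides the ambient spaces, using theorems of Suslin, Karoubi, Schlichting and Weibel which are stated there. Fronts are studied in Section \ref{sfront}. They generalize the description of hypersurfaces by light rays used in Laguerre geometry \cite{cecil}. Our basic move, Lemma \ref{turn}, is a variant of Ribaucour's cyclic systems \cite{dar} and of the partial tubes of Carter and West \cite{cw}, and we combine it with the parking manoeuvre familiar from control theory. The proof is completed in Section \ref{sproof}, and some open questions are collected in the last section.

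\section{Riemannian metrics with orthogonal coordinates}\label{sortho}

Manifolds are Hausdorff and second countable, and have no boundary unless one is mentioned.

\begin{defi}\label{defi-ortho}
Local coordinates $x_1,\ldots,x_n$ are {\em orthogonal} for a metric $g$ if $g=\sum_i a_i^2\,dx_i\otimes dx_i$ for some positive functions $a_i$. The metric {\em has orthogonal coordinates} if every point lies in the domain of such a system.
\end{defi}

\begin{rem}\label{convex}
Coordinates which are orthogonal for $g_0$ and $g_1$ are orthogonal for every metric $f_0g_0+f_1g_1$, where $f_0,f_1$ are functions. In particular, having orthogonal coordinates is a conformally invariant property. Since every conformal class contains a complete metric \cite{no}, completeness will need no further attention.
\end{rem}

We call a hypersurface of a flat manifold {\em holonomic} if, near each point, it has orthogonal coordinates whose coordinate vector fields are principal directions.

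\begin{ex}\label{mould}
Let $y$ parametrize a holonomic hypersurface of $\R^d$ with unit normal $\nu$, and let $(t(\tau),h(\tau))$ be a plane curve of unit speed with $|t|$ small. Then $(y+t\nu,h)$ parametrizes a holonomic hypersurface of $\R^{d+1}$. Indeed, its unit normal is $(h'\nu,-t')$. The derivatives of the position and of the normal are multiples of $(\partial_iy,0)$ in the $i$-th principal coordinate, and multiples of $(t'\nu,h')$ in the variable $\tau$.
\end{ex}

\begin{lemma}\label{terrace}
Let $\Sigma$ be a compact $d$-manifold whose boundary is empty or connected. Let $T=\Sigma\times(-1,1)$ carry the flat metric induced by a local diffeomorphism $\Psi:T\to\R^d\times\R$. Assume that $\Psi(y,t)=(\varphi(y),ct)$ for $y$ near $\partial\Sigma$, where $c$ is a constant. Then $\Sigma\times\{0\}$ is isotopic in $T$ to a holonomic hypersurface, by an isotopy which near $\partial\Sigma$ is a translation in $t$.
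\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $h$ be the last component of $\Psi$ and $\partial_h$ the vertical unit vector field. We split the gradient of a function $s$ into its horizontal and vertical parts, $\nabla s=\nabla's+s_h\partial_h$.

{\em Step 1: preparation.} After a small perturbation, the hypersurface, still called $\Sigma$, is the regular zero set of a function $s$ which equals $t$ near the lateral boundary of $T$, and $h|_\Sigma$ has finitely many critical values $v_i$. We arrange that the critical set at each level $v_i$ is a single point, except for the level of $\partial\Sigma$, where it is a closed collar. The critical points are the zeros of $\nabla's$ on $\Sigma$, so $s_h$ has a constant sign $\omega_i$ on the critical set of level $v_i$.

We may assume that $\omega_is_h>0$ on the whole of $\Sigma\cap\{h=v_i\}$. To see this, take a function $\beta\ge0$ with compact support in $\{\nabla's\ne0\}$, equal to $1$ on the compact set $\{s=0,\ h=v_i,\ \omega_is_h\le0\}$. Take a function $\eta(h)$ supported near $v_i$, with $\eta(v_i)=0$, with $\omega_i\eta'(v_i)$ large, and with $\sup|\eta|$ so small that $\nabla'(s+\lambda\beta\eta)\ne0$ on the support of $\beta$ for all $\lambda\in[0,1]$. Replacing $s$ by $s+\beta\eta$ changes $\Sigma$ by an isotopy, creates no critical point, and has the desired effect.

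{\em Step 2: terraces.} Choose disjoint closed intervals $\Lambda_i$ centred at the $v_i$, and then $\varepsilon>0$, such that the set $\{|s|\le4\varepsilon\}$ is compact and has the following properties: on it, $\omega_is_h>0$ whenever $h\in\Lambda_i$, and $\nabla's\neq0$ unless $h$ lies in the open middle half $\Lambda_i'$ of some $\Lambda_i$. Put $R=\{|s|\le3\varepsilon\}$.

Cut $R$ into slabs $h_{l-1}\le h\le h_l$ of very small thickness. Choose $e\in[\varepsilon,2\varepsilon]$ such that $\pm e$ are regular values of $s$ on each slice $\{h=h_l\}$. Choose numbers $e_l=\pm e$, with $e_{l+1}=e_l$ if $[h_l,h_{l+1}]$ is contained in some $\Lambda_i$, and $e_{l+1}=-e_l$ otherwise. On the $l$-th slab, let $s_l$ be the function which is constant along verticals and equals $s-e_l$ at height $h_l$. At height $h_l$, the difference $s_{l+1}-s_l$ has a constant sign $\omega(l)$. This is $\omega_i$ in the first case above, and the sign of $e_l$ in the second.

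The union of the sets $\{s_l\le0\}$ contains $\{s=-3\varepsilon\}$ and misses $\{s=3\varepsilon\}$. Its frontier $\Sigma_1$ in $R$ consists of two kinds of faces:
\begin{itemize}
\item vertical walls $\{s_l=0\}=C_l\times[h_{l-1},h_l]$, where $C_l$ is a closed hypersurface of the slice $\{h=h_l\}$;
\item horizontal terraces $\{h=h_l,\ s_ls_{l+1}\le0\}$, with outward normal $\omega(l)\partial_h$.
\end{itemize}
They meet along pairwise disjoint corners. Near the lateral boundary, $\Sigma_1$ is a single terrace.

At each point of $\Sigma_1$ there is a vector $X$ with $ds(X)>0$ which points strictly outward across each face through that point. If $h\in\Lambda_i'$, take $\omega_i\partial_h$, and add a small positive multiple of $\nabla s_l$ if the point is on the $l$-th wall. Otherwise $|\nabla's|$ is bounded below, so that $\langle\nabla's,\nabla s_l\rangle>0$ if the slabs are thin enough. In this case take $\nabla's$, and add a small positive multiple of $\omega(l)\partial_h$ if the point is on the $l$-th terrace. A partition of unity gives a vector field $X$ on $R$ with these properties, satisfying $ds(X)>0$ everywhere and equal to $\partial_t$ near the lateral boundary. It still points outward after the corners of $\Sigma_1$ are rounded. Each of its trajectories runs from $\{s=-3\varepsilon\}$ to $\{s=3\varepsilon\}$, and crosses $\Sigma$ and the rounded $\Sigma_1$ exactly once. These two hypersurfaces are therefore isotopic.

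{\em Step 3: the walls.} By induction, $C_l$ can be made holonomic by an isotopy of the slice supported in an arbitrarily thin tubular neighbourhood of $C_l$. Perform this isotopy at all heights in $[h_{l-1},h_l]$, and damp it out just above and below. As the corners are disjoint, this does not affect the other walls, and it turns $\Sigma_1$ into a terraced hypersurface with holonomic walls. Rounding the corners as in Example \ref{mould} gives a holonomic hypersurface.
\end{proof}

\begin{prop}\label{fill}
Let $D$ be a closed ball of dimension $n\ge2$, and let $\varphi$ be a local diffeomorphism from a neighbourhood of $\partial D$ to $\R^n$. Assume that $d\varphi\oplus\id$ extends to a trivialization of $TD\oplus\R$. Then $D$ carries a metric with orthogonal coordinates which, near $\partial D$, is the pull-back of the Euclidean metric by $\varphi$.
\end{prop}

\begin{proof}
By Hirsch's theorem \cite{hir}, there is an immersion $D\to\R^{n+1}$ equal to $(\varphi,0)$ near $\partial D$. Apply Lemma \ref{terrace} to a tubular neighbourhood of this immersion, and take the metric induced on the resulting hypersurface.
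\end{proof}

\section{Haefliger structures}\label{shaef}

A {\em Haefliger structure} of codimension $k$ on a topological space $X$ \cite{hae} consists of an open cover $(X_\alpha)$, of continuous maps $\varphi_\alpha$ from $X_\alpha$ to $k$-manifolds $U_\alpha$, and of germs of diffeomorphisms
$$\gamma_{\beta\alpha}(x):(U_\alpha,\varphi_\alpha(x))\to(U_\beta,\varphi_\beta(x)),\qquad x\in X_\alpha\cap X_\beta.$$
These satisfy the cocycle condition and, locally in $x$, are the germs of a single diffeomorphism. No regularity is required of the $\varphi_\alpha$. The bundles $\varphi_\alpha^*TU_\alpha$ glue together to form the {\em normal bundle}.

A {\em transverse metric} is a family of metrics on the $U_\alpha$ preserved by the $\gamma_{\beta\alpha}(x)$, and the same definition applies to any other kind of local object on $k$-manifolds. We freely refine the cover and shrink the $U_\alpha$, so that only the germs at the points $\varphi_\alpha(x)$ matter. Haefliger structures with their transverse objects can be pulled back by continuous maps and glued over open covers. For a fixed structure, transverse objects can also be glued over locally finite closed covers.

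\begin{prop}\label{reduction}
Let $M$ be a manifold of dimension $n\ge2$, with a Haefliger structure of codimension $n$ whose normal bundle is stably isomorphic to $TM$. If this structure has a transverse metric with orthogonal coordinates, then $M$ carries a metric with orthogonal coordinates.
\end{prop}

\begin{proof}
Gluing neighbourhoods of the graphs of the $\varphi_\alpha$ as in \cite{hae}, one obtains a manifold $\Omega$ with a smooth foliation of codimension $n$. Let $\nu$ be its normal bundle. The foliation has an invariant transverse metric with orthogonal coordinates, and there is a smooth map $s:M\to\Omega$ such that $s^*\nu$ is stably isomorphic to $TM$. Cover $\Omega$ by open sets on which the foliation is given by a submersion $\pi$ to $\R^n$, whose components are orthogonal coordinates. Triangulate $M$ so that $s$ maps each closed simplex into one of these sets.

Since $\dim M=n$, there is an isomorphism $\Phi:TM\oplus\R\to s^*\nu\oplus\R$. Over the $(n-1)$-skeleton, any two nowhere vanishing sections of a bundle of rank $n+1$ are homotopic. We may therefore assume that $\Phi=\Phi_0\oplus\id$ near this skeleton. We now use the Gromov--Phillips theorem, in its $C^0$-dense form near a polyhedron of positive codimension \cite[Chapters 7 and 14]{em}. It provides an arbitrarily $C^0$-small homotopy of $s$, after which $s$ is transverse to the foliation near the skeleton, and its normal derivative $ds$ is homotopic there to $\Phi_0$ through isomorphisms. Deforming $\Phi$ accordingly, we get $\Phi=ds\oplus\id$ near the skeleton.

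The transverse metric pulls back to a metric $g$ with orthogonal coordinates near the skeleton. Let $\Delta$ be an $n$-simplex and put $\varphi=\pi\circ s:\Delta\to\R^n$. Near $\partial\Delta$, the components of $\varphi$ are orthogonal coordinates for $g$. Choose a ball $D$ in the interior of $\Delta$, so large that this holds on the closure of $\Delta\setminus D$. By Remark \ref{convex}, we can modify $g$ away from $\partial\Delta$ so that it is the pull-back of the Euclidean metric near $\partial D$. The isomorphism $\Phi$ provides the trivialization required in Proposition \ref{fill}, which extends $g$ over $D$.
\end{proof}

\section{Systems of quadratic spaces}\label{squad}

Let $W$ be a real vector space with a non-degenerate symmetric bilinear form of signature $(q+k,q)$, $k\ge0$. If $k=0$ we call $W$ {\em split}. Denote by $\cI(W)$ the manifold of maximal isotropic subspaces of $W$. These have dimension $q$. In an orthogonal splitting $W=W_+\oplus W_-$ into definite subspaces, they are the graphs of the anti-isometric embeddings $W_-\to W_+$. Hence $\cI(W)=O(q+k)/O(k)$ is compact and $(k-1)$-connected. For $I\in\cI(W)$, the space
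$$E_I:=I^\perp/I$$
is Euclidean of dimension $k$. In particular, every null vector of $I^\perp$ belongs to $I$.

\begin{lemma}\label{generic}
If $Z\subset\cI(W)$ is semialgebraic of dimension at most $k-1$, there exists $J\in\cI(W)$ such that $I\cap J=0$ for all $I\in Z$.
\end{lemma}

\begin{proof}
We may assume $q\ge1$. The subspaces $J$ containing a given null line $\ell$ form a copy of $\cI(\ell^\perp/\ell)$, which has codimension $q+k-1$. The lines contained in some $I\in Z$ form a family of dimension at most $(q-1)+(k-1)$.
\end{proof}

Let $\cW$ be the following category, due to Giffen \cite{cl}, \cite{sch}. Its objects are the split spaces. A morphism $V'\to V$ is an isotropic subspace $L\subset V$ together with an isometry $L^\perp/L\to V'$. Let $\R^k$ be the standard Euclidean space. We write
$$p:L^\perp\oplus\R^k\to V'\oplus\R^k$$
for the projection associated with a morphism. Then $I\mapsto p^{-1}(I)$ is a map $\cI(V'\oplus\R^k)\to\cI(V\oplus\R^k)$, and $p$ identifies $E_{p^{-1}(I)}$ with $E_I$. We also have inclusions $\cI(V\oplus\R^{k-1})\subset\cI(V\oplus\R^k)$, under which $E_I$ becomes $E_I\oplus\R$.

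\begin{defi}
A {\em system} on a simplicial complex $K$ is a functor $\sigma\mapsto V_\sigma$ from the poset of simplices of $K$ to $\cW$. A {\em $k$-field} $I$ for this system is a family of continuous maps $I_\sigma:\sigma\to\cI(V_\sigma\oplus\R^k)$, defined on the closed simplices, such that $I_\sigma=p^{-1}(I_\rho)$ on every face $\rho$ of $\sigma$. The spaces $E_{I_\sigma(x)}$ then form a vector bundle $E_I$ of rank $k$ over $K$.
\end{defi}

We need three known results. Let $GL$ and $O_{\infty,\infty}$ be the unions of the groups $GL(q,\R)$ and $O(q,q)$, with the {\em discrete} topology. Let $BGL^+$ and $G:=BO_{\infty,\infty}^+$ be the plus constructions on their classifying spaces. A flat $O(q,q)$-bundle splits topologically as $V_+\oplus V_-$. This defines a map $G\to BO\times BO$, and a map $d:G\to BO$ corresponding to $V_+-V_-$.

\begin{enumerate}
\item[(K1)] The inclusions of the groups $O(q,q)$ into $\cW$ induce a map $G\to B\cW$, whose homotopy fibre is the hyperbolic map $BGL^+\to G$, given by $A\mapsto A\oplus{}^t\!A^{-1}$. This is Giffen's theorem, proved by Schlichting \cite{sch}, restricted to the components of the base points.
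\item[(K2)] The maps $BGL^+\to BO$ and $G\to BO\times BO$ induce isomorphisms on homotopy groups with coefficients in $\Z/m$, for all $m\geq 2$. The first statement is due to Suslin \cite{sus} and the second to Karoubi \cite{kar}; see also \cite[Appendix D]{ksw}.
\item[(K3)] The map $d$ is surjective on rational homotopy groups. In fact, by the computation of the higher Witt groups of $\R$ by Karoubi, Schlichting and Weibel \cite{ksw}, the image of $\pi_i(G)$ in $\pi_i(BO)$ has index at most $2$.
\end{enumerate}

\begin{prop}\label{system}
Let $\xi$ be a real vector bundle over a finite-dimensional, locally finite simplicial complex $K$. Some subdivision of $K$ carries a system such that $E_I$ is stably isomorphic to $\xi$ for every $k$ and every $k$-field $I$.
\end{prop}

\begin{proof}
Let $P_k$ be the homotopy colimit of the functor $V\mapsto\cI(V\oplus\R^k)$ on $\cW$, and let $P=\bigcup_kP_k$. The projection $P\to B\cW$ is a weak equivalence, because $\cI(V\oplus\R^k)$ is $(k-1)$-connected. The spaces $E_I$ form stably compatible bundles over the $P_k$. They define a map $P\to BO$, hence a map
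$$S:B\cW\to BO.$$
A system on $K$ has a classifying map $c:K\to B\cW$. Since $K$ is the homotopy colimit of its closed simplices, a $k$-field $I$ gives a lift of $c$ to $P_k$. The stable class of $E_I$ is therefore $S\circ c$.

Every homotopy class of maps $K\to B\cW$ comes from a system on a subdivision of $K$. Indeed, subdividing $\cW$ twice yields a poset $\mathcal P$ and a functor $\mathcal P\to\cW$ which is a weak equivalence. One approximates the map $K\to B\mathcal P$ by a simplicial map, and sends each simplex to the largest vertex of its image. It thus suffices to show that $S$ has a section up to homotopy.

For $I\in\cI(W)$, the projections $I\to W_-$ and $I^\perp\to W_+$ are isomorphisms. Hence the restriction of $S$ to $BO_{\infty,\infty}$ is the class $V_+-V_-$. As the plus construction is a stable homotopy equivalence, the composite $G\to B\cW\to BO$ agrees with $d$ on every finite complex mapped to $G$.

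Under the isomorphisms (K2), the hyperbolic map becomes the diagonal
$$\pi_i(BO;\Z/m)\to\pi_i(BO;\Z/m)\oplus\pi_i(BO;\Z/m),$$
which is injective. By (K1), the group $\pi_i(B\cW;\Z/m)$ is its cokernel, and $d$ identifies this cokernel with $\pi_i(BO;\Z/m)$. So $S$ is bijective on homotopy with finite coefficients. It is also bijective on $\pi_1$, since $\pi_1(G)=\Z/2\oplus\Z/2$ and $\pi_1(B\cW)$ is the quotient of this group by the diagonal. The homotopy fibre of $S$ is therefore connected, and its homotopy groups are uniquely divisible.

The space $B\cW$ is a connected $H$-space under orthogonal sum. Rationalization preserves fibrations of connected nilpotent spaces \cite{hmr}, and it does not change the fibre of $S$. Thus $S$ is the homotopy pull-back of $S_\Q:B\cW_\Q\to BO_\Q$ along $BO\to BO_\Q$. Now $B\cW_\Q$ is a product of rational Eilenberg--MacLane spaces, and $S_\Q$ is surjective on homotopy groups by (K3). We can therefore find a map $\prod_{j\ge1}K(\Q,4j)\to B\cW_\Q$ whose composite with $S_\Q$ is a weak equivalence. This gives a homotopy section of $S_\Q$, and hence one of $S$.
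\end{proof}

\section{Fronts}\label{sfront}

In this section $W$ has signature $(q+k,q)$. We fix an auxiliary Euclidean norm $|\cdot|$ on $W$. On a space $V\oplus\R^k$ we take the orthogonal sum of a norm on $V$ and the standard norm.

\begin{defi}\label{defi-front}
A {\em front} in $W$, defined on a $k$-manifold $U$, is a pair $F=(A,\iota)$. Here $A$ is a smooth family of affine subspaces $A(u)\subset W$ with directions $I(u)\in\cI(W)$, and $\iota:TU\to E_I$ is a bundle isomorphism. We require that near each point there be coordinates, called {\em adapted}, such that the vectors $\iota_i:=\iota(\partial_i)$ are pairwise orthogonal and
\begin{equation}\label{front}
\partial_if\in\R\,\iota_i+I\qquad\text{for all $i$ and all local sections $f$ of $A$.}
\end{equation}
The map $I$ is the {\em Gauss map} of $F$, and $g_F:=\langle\iota\,\cdot,\iota\,\cdot\rangle$ is the {\em metric} of $F$.
\end{defi}

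Adapted coordinates are orthogonal for $g_F$. Condition \eqref{front} holds as soon as it holds for one section of $A$ and for the members of a local frame of $I$.

Write $\partial_if\equiv h_i\,\iota_i$ modulo $I$. Two sections which agree at $u$ have the same derivative modulo $I(u)$, so the numbers $h_i(u)$ depend only on the point $z=f(u)$ of $A(u)$. They are the eigenvalues of $\iota^{-1}\circ df$. We call $z$ {\em positive} if they are all positive. We say that $F$ is {\em $(r,\delta)$-controlled at $u$} if $A(u)$ contains a point of norm at most $\delta$, and all the points of $A(u)$ of norm less than $r$ are positive.

For orientation, the light rays in Minkowski space which leave a holonomic hypersurface of $\R^{k+1}$ orthogonally, on a given side, form a front. Its positive points are those between the two nearest focal points of each ray. We shall use the following examples.

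\begin{ex}\label{ex-front}
(a) For $J\in\cI(W)$, the {\em flat front} $F_J$ is defined on $U=E_J$ by letting $A(u)$ be the coset $u\subset J^\perp$, with $\iota=\id$. All its points are positive.

(b) A morphism $V'\to V$ in $\cW$ transforms a front $F=(A,\iota)$ in $V'\oplus\R^k$ into the front $p^{-1}F=(p^{-1}(A),\iota)$ in $V\oplus\R^k$. The metric is unchanged, and $z$ is positive if and only if $p(z)$ is.

(c) Let $F=(A,\iota)$ be a front in $V\oplus\R^{k-1}$ defined on $U$, and let $e_k$ be the last basis vector of $\R^k$. The family $A(u)+\tau e_k$, with $\iota(\partial_\tau)=e_k$, is a front $F\times\R$ in $V\oplus\R^k$ defined on $U\times\R$. For a transverse front, we define $F\times\R$ by using the charts $(\varphi_\alpha,0):X_\alpha\to U_\alpha\times\R$.
\end{ex}

The last example is a special case of the following notion.

\begin{defi}
A {\em strip} in $W$, defined on a $(k-1)$-manifold $U$, is a triple $C=(A,a,\iota)$. Here $A$ is a family of affine subspaces with directions $I\in\cI(W)$, $a$ is a unit section of $E_I$, and $\iota$ is an isomorphism from $TU$ to the orthogonal complement of $a$ in $E_I$. We require that near each point there be coordinates such that the $\iota_i$ are pairwise orthogonal and
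\begin{equation}\label{strip}
\partial_iw\in\R\,\iota_i+I
\end{equation}
whenever $w$ is a local section of $A$, a local section of $I$, or a local representative of $a$.
\end{defi}

The family $A(u)+\tau a(u)$, with $\iota(\partial_\tau)=a$, is then a front on $U\times\R$, which we call the {\em front of $C$}. It gives a meaning to positivity for the points of $B(u):=A(u)+\R\,a(u)$. The strip is {\em $(r,\delta)$-controlled at $u$} if $A(u)$ contains a point of norm at most $\delta$, and all the points of $B(u)$ of norm less than $r$ are positive.

\smallskip

We now describe a half-turn which brings a prescribed null vector into the Gauss map of a strip. Let $C=(A,a,\iota)$ be a strip, and let $j\in W$ be a null vector which belongs to no $I(u)$. Then $j$ is not orthogonal to $I(u)$. Put
$$A_0=A\cap j^\perp,\qquad I_0=I\cap j^\perp.$$
Choose locally a section $\zeta$ of $I$ with $\langle\zeta,j\rangle=1$, and represent $a$ and the values of $\iota$ by vectors orthogonal to $j$. These choices are unique modulo $I_0$. Put $b=\zeta+\frac12j$ and $b'=\zeta-\frac12j$. The vectors $a,b,b'$ have squares $1,1,-1$. They are orthogonal to each other, to $I_0$ and to the values of $\iota$. For $\theta\in\R$, set
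\begin{equation}\label{theta}
a_\theta=\cos\theta\,a+\sin\theta\,b,\qquad\zeta_\theta=-\sin\theta\,a+\cos\theta\,b+b',\qquad I_\theta=I_0\oplus\R\,\zeta_\theta.
\end{equation}
(The value $\theta=0$ will only be used in $a_\theta$, $\zeta_\theta$ and $C_\theta$; the symbol $I_0$ always means $I\cap j^\perp$.) Then $I_0\oplus\R\zeta_\theta$ is maximal isotropic, and $\zeta_0=2\zeta$, $\zeta_\pi=-j$.

\begin{lemma}\label{turn}
With this notation, the following statements hold.
\begin{enumerate}
\item[(i)] For each $\theta$, the triple $C_\theta=(A_0+\R\zeta_\theta,a_\theta,\iota)$ is a strip. We have $C_0=C$, and the affine subspaces of $C_\pi$ are $A_0+\R j$.
\item[(ii)] Let $\gamma=(\gamma_1,\gamma_2):\R\to\R^2$ be an immersed curve with tangent angle $\theta(\tau)$. Then
$$A^\gamma(u,\tau)=A_0+\gamma_1(\tau)\,a+\gamma_2(\tau)\,b+\R\,\zeta_{\theta(\tau)},\qquad\iota(\partial_\tau)=a_{\theta(\tau)},$$
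defines a front $F^\gamma$ on $U\times\R$. On any interval where $\gamma(\tau)=\tau(\cos\theta,\sin\theta)$ with $\theta$ constant, it coincides with the front of $C_\theta$.
\item[(iii)] Let $r>0$, and let $Z\subset\cI(W)$ be a compact set of subspaces not containing $j$. There exist $r',c,\delta_0>0$, depending only on $r$, $Z$ and $j$, with the following property. Assume that $I(u)\in Z$, that $C$ is $(r,\delta)$-controlled at $u$ with $\delta<\delta_0$, and that the curvature of $\gamma$ is at most $1$ in absolute value. Then every $C_\theta$ is $(r',c\delta)$-controlled at $u$, and $F^\gamma$ is $(r',c\delta)$-controlled at $(u,\tau)$ whenever $|\gamma(\tau)|\le2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a section of $A_0$ or of $I_0$, or one of the vectors $a$, $\zeta$. Then $\langle w,j\rangle$ is constant, so $\partial_iw$ is orthogonal to $j$, and \eqref{strip} improves to
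\begin{equation}\label{improved}
\partial_iw\in\R\,\iota_i+I_0.
\end{equation}
Since $j$ is constant, \eqref{improved} also holds for $b$, $b'$, $a_\theta$ and $\zeta_\theta$. This proves (i).

Let $f_0(u)$ be a section of $A_0$ and $\lambda$ a constant, and consider the section
$$f=f_0+\gamma_1a+\gamma_2b+\lambda\zeta_{\theta(\tau)}$$
of $A^\gamma$. By \eqref{improved} we have $\partial_if\in\R\iota_i+I_0$. Moreover
\begin{equation}\label{tau}
\partial_\tau f=|\gamma'|\,(1-\lambda\kappa)\,a_{\theta(\tau)},
\end{equation}
where $\kappa=\theta'/|\gamma'|$ is the curvature of $\gamma$. The differences of such sections span the direction of $A^\gamma$, so (ii) follows.

For (iii), note that by compactness $\zeta$ and $a$ can be chosen with norm bounded in terms of $Z$ and $j$. Sliding a point of $A(u)$ of norm at most $\delta$ along $\zeta$, we get a point $z_*\in A_0(u)$ with $|z_*|\le c_1\delta$. The point $z_*+\gamma_1a+\gamma_2b$ lies in $A^\gamma(u,\tau)$, and its norm is $O(\delta)$ if $|\gamma(\tau)|\le2\delta$.

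Now let $z=f(u,\tau)$ be any point of $A^\gamma(u,\tau)$, with $\tau$ arbitrary and $f$ as above. Expanding $b$ and $b'$, we find
$$f(\cdot,\tau)=\bar f+\mu j,$$
where $\mu$ is a constant and $\bar f$ is a section of $A+(\gamma_1-\lambda\sin\theta)a$. The sections $f$ and $\bar f$ have the same coefficients $h_i$ in the directions of $U$. By \eqref{tau}, $z$ is therefore positive provided that $|\lambda|<1$ and that the point $\bar z=z-\mu j$ of $B(u)$ is positive for $C$. On the other hand,
$$\lambda=-\langle z-z_*,b'\rangle,\qquad\mu=\langle z-z_*,\zeta\rangle.$$
Hence $|\lambda|$ and $|\bar z|$ are at most $c_2(|z|+\delta)$, independently of $\gamma$ and $\tau$. It suffices to choose $r'$ and $\delta_0$ such that $c_2(r'+\delta_0)<\min(r,1)$. The assertion on $C_\theta$ is the case where $\gamma$ is a straight line.
\end{proof}

The next proposition is the main step of the construction. It is essential that $Z'$ and $r'$ do not depend on $\delta$. A transverse front is called $(r,\delta)$-controlled if it is so at all the points $\varphi_\alpha(x)$, and its Gauss map is the map $x\mapsto I(\varphi_\alpha(x))$.

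\begin{prop}\label{cone}
Let $V$ be a split space, $k\ge1$ and $r>0$. Let $Z\subset\cI(V\oplus\R^{k-1})$ be a compact semialgebraic set of dimension at most $k-1$. There exist a compact semialgebraic set $Z'\subset\cI(V\oplus\R^k)$ of dimension at most $k$, and constants $r',c,\delta_0>0$, with the following property.

Let $X$ be a space with a Haefliger structure of codimension $k-1$ and a transverse front $F$ in $V\oplus\R^{k-1}$. Assume that the Gauss map of $F$ takes values in $Z$, and that $F$ is $(r,\delta)$-controlled for some $\delta<\delta_0$. Then $F\times\R$, together with its Haefliger structure, extends to the cone over $X$ as an $(r',c\delta)$-controlled transverse front in $V\oplus\R^k$ whose Gauss map takes values in $Z'$. Near the base of the cone, the extension is the pull-back of $F\times\R$ by the projection onto $X$.
\end{prop}

\begin{proof}
Put $W=V\oplus\R^k$. Then $F\times\R$ is the front of the $(r,\delta)$-controlled transverse strip $C^0=(A,e_k,\iota)$. By Lemma \ref{generic}, there is $J\in\cI(W)$ with $I\cap J=0$ for all $I\in Z$. Let $j_1,\ldots,j_q$ be a basis of $J$, and let $J_s$ be the span of $j_1,\ldots,j_s$.

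Define strips $C^1,\ldots,C^q$ by $C^s=(C^{s-1})_\pi$, the half-turn being taken with $j=j_s$. By induction, the affine subspaces and the Gauss map of $C^s$ are
$$(A\cap J_s^\perp)+J_s\qquad\text{and}\qquad(I\cap J_s^\perp)+J_s.$$
The latter does not contain $j_{s+1}$, because $I\cap J=0$, so the next half-turn is defined. All these constructions commute with local diffeomorphisms, and therefore apply to transverse strips.

The pair $(I,a)$ belonging to $C^s$ is a continuous semialgebraic function of the initial $I\in Z$. Adding the angle $\theta$ as one more parameter, we see from \eqref{theta} that the Gauss maps of all the strips $C^s_\theta$ and of all the fronts $F^\gamma$ built from them lie in a compact semialgebraic set $Z'$ of dimension at most $k$. This set depends only on $Z$ and $J$, and we include $J$ in it. Applying Lemma \ref{turn}(iii) $q$ times, we obtain constants $r',c,\delta_0$ such that all these strips are $(r',c\delta)$-controlled. So are the fronts $F^\gamma$ at the points where $|\gamma|\le2\delta$, provided that $\gamma$ has curvature at most $1$.

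Suppose given fronts on neighbourhoods of the relevant points of $U_\alpha\times\R$, preserved by the maps $\gamma_{\beta\alpha}\times\id$, and a path $\tau(t)$, $t\in[0,1]$. The charts $(x,t)\mapsto(\varphi_\alpha(x),\tau(t))$ then define a transverse front on $X\times[0,1]$. We say that we {\em run} the front along the path. We take the paths to be constant near their ends, so that such cylinders can be stacked. A path is allowed to go backwards.

{\em Step 1: from $C^{s-1}$ to $C^s$.} Write $C=C^{s-1}$. Let $\chi$ be a smooth function equal to $0$ for $\tau\le-\delta$ and to $1$ for $\tau\ge\delta$. For an integer $N$, put $\theta_l=l\pi/N$ and
$$\gamma^{l}(\tau)=\tau\exp\big(i\theta_l+i\pi\chi(\tau)/N\big)\in\mathbb C=\R^2,\qquad0\le l<N.$$
If $N$ is large enough, depending on $\delta$, these curves are immersed with curvature at most $1$. For $l=0,\ldots,N-1$ in turn, we run
\begin{itemize}
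\item the front of $C_{\theta_l}$ from $\tau=0$ back to $\tau=-2\delta$;
\item the front $F^{\gamma^l}$ from $\tau=-2\delta$ to $\tau=2\delta$;
\item the front of $C_{\theta_{l+1}}$ from $\tau=2\delta$ back to $\tau=0$.
\end{itemize}
By Lemma \ref{turn}(ii), the germs match at each junction. We obtain a cylinder joining the fronts of $C^{s-1}$ and $C^s$, both taken at $\tau=0$. It is $(r',c\delta)$-controlled, since $|\gamma|\le2\delta$ throughout.

{\em Step 2: from $C^q$ to the flat front.} Write now $C^q=(A,a,\iota)$. The subspaces $A(u)$ lie in $J^\perp$ and have direction $J$. Thus $A(u)+\tau a(u)$ is a point $Y_\alpha(u,\tau)$ of $E_J$, and in adapted coordinates
$$dY_\alpha(\partial_i)=h_i\,\iota_i,\qquad dY_\alpha(\partial_\tau)=a=\iota(\partial_\tau).$$
For $u=\varphi_\alpha(x)$ and $0\le\tau\le2\delta$, the space $A(u)+\tau a(u)$ contains a point of norm $O(\delta)$. After decreasing $\delta_0$ this point is positive, so $h_i>0$. In particular, $Y_\alpha$ is a local diffeomorphism near these points.

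Let $\chi_1(\tau)$ be a function with values in $[0,1]$, equal to $0$ near $0$ and to $1$ near $2\delta$. Put
$$\iota'=(1-\chi_1)\,\iota+\chi_1\,dY_\alpha.$$
Each $\iota'_i$ is a positive multiple of $\iota_i$. Hence $(A+\tau a,\iota')$ is a front with the same adapted coordinates, and all its points are positive. Run it from $\tau=0$ to $\tau=2\delta$.

Near $\tau=2\delta$, this front is the pull-back of the flat front $F_J$ by $Y_\alpha$, and $Y_\beta\circ(\gamma_{\beta\alpha}\times\id)=Y_\alpha$. At the end of the cylinder, the Haefliger structure and its transverse front are therefore induced from $F_J$ by a single continuous map $Y:X\to E_J$, whose values are cosets containing a point of norm $O(\delta)$. Contracting $Y$ linearly to $0$ extends them over the rest of the cone. After enlarging $c$, the whole extension is $(r',c\delta)$-controlled.
\end{proof}

\section{The existence theorem}\label{sproof}

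\begin{prop}\label{skeleta}
Let $K$ be a locally finite simplicial complex of dimension $n$, equipped with a system $(V_\sigma)$. Then $K$ has a Haefliger structure of codimension $n$, with a transverse metric having orthogonal coordinates, whose normal bundle is $E_I$ for some $n$-field $I$.
\end{prop}

\begin{proof}
Fix an auxiliary norm on each $V_\sigma$. By a {\em $k$-structure} we mean a Haefliger structure of codimension $k$ on the $k$-skeleton of $K$, together with a transverse front $F_\sigma$ in $V_\sigma\oplus\R^k$ over each closed simplex $\sigma$ of dimension at most $k$, such that $F_\sigma=p^{-1}F_\rho$ over every face $\rho$ of $\sigma$. We prove the following statement by induction on $k$.

\smallskip
{\em For each simplex $\sigma$ of dimension at most $k$, there are a number $r_\sigma>0$ and a compact semialgebraic set $Z_\sigma\subset\cI(V_\sigma\oplus\R^k)$ of dimension at most $k$, with the following property. For any family of positive numbers $\delta_\sigma$, there is a $k$-structure in which each $F_\sigma$ is $(r_\sigma,\delta_\sigma)$-controlled and has its Gauss map in $Z_\sigma$.}
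\smallskip

For $k=0$, take at each vertex $\sigma$ the flat front of some $J\in\cI(V_\sigma)$, which is defined on a point.

Assume the statement for $k-1$, and consider one of the $(k-1)$-structures it provides. Replace each $F_\rho$ by $F_\rho\times\R$; this affects neither $Z_\rho$ nor the control. Let $\sigma$ be a $k$-simplex. The fronts $p^{-1}F_\rho$, where $\rho$ runs over the proper faces of $\sigma$, glue to a transverse front in $V_\sigma\oplus\R^{k-1}$ over $\partial\sigma$. Its Gauss map lies in the union of the images of the $Z_\rho$. By Example \ref{ex-front}(b), it is $(r,c\max_\rho\delta_\rho)$-controlled, where $r$ and $c$ do not depend on the $\delta_\rho$.

Proposition \ref{cone} now provides $Z_\sigma$ and $r_\sigma$, independently of the $\delta_\rho$. Given $\delta_\sigma$, it also provides an $(r_\sigma,\delta_\sigma)$-controlled extension over the cone $\sigma$, as soon as the $\delta_\rho$ are small enough. Each $\rho$ is a face of only finitely many $\sigma$, so all these smallness conditions can be met at once. Near $\partial\sigma$ the extension is pulled back from $\partial\sigma$. Hence the Haefliger structures glue to one on the $k$-skeleton, and the induction is complete.

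In an $n$-structure, the Gauss maps of the $F_\sigma$ form an $n$-field $I$, and the isomorphisms $\iota$ identify the normal bundle with $E_I$. The metrics $g_{F_\sigma}$ agree over common faces. They define a transverse metric, for which adapted coordinates are orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be a manifold of dimension $n$, which we may assume to be at least $2$. By Proposition \ref{system}, some triangulation of $M$ carries a system such that $E_I$ is stably isomorphic to $TM$ for every $n$-field $I$. Proposition \ref{skeleta} then provides a Haefliger structure satisfying the hypotheses of Proposition \ref{reduction}. So $M$ carries a metric with orthogonal coordinates, which can be made complete by Remark \ref{convex}.
\end{proof}

\begin{cor}\label{cor-dense}
Every Riemannian metric $g$ on a closed manifold $M$ is the limit, in $L^p$ for all finite $p$, of a sequence of metrics with orthogonal coordinates.
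\end{cor}

\begin{proof}
We may assume that $M$ is connected, of dimension at least $2$. Let $g_0$ be a metric given by Theorem \ref{main}. By Remark \ref{convex}, we can make it Euclidean on some small ball. Given $0<\varepsilon<1$, choose finitely many disjoint closed coordinate balls $B_i$ whose complement has volume less than $\varepsilon$, such that $g$ is $\varepsilon$-close on $B_i$ to a metric $g_i$ with constant coefficients. By the disc theorem \cite{pal}, some diffeomorphism $\psi$ of $M$ maps each $(B_i,g_i)$ homothetically into the Euclidean ball. A suitable conformal multiple of $\psi^*g_0$ then equals $g_i$ on $B_i$ and is bounded by $3g$ everywhere. These metrics converge to $g$ in $L^p$ as $\varepsilon\to0$.
\end{proof}

\section{Open questions}

The proof above leaves several problems untouched.

-- Are the metrics with orthogonal coordinates dense in the $C^0$ topology? They are not $C^2$-dense on $\mathbb{CP}^m$ for $m\ge3$, as the obstruction found in \cite{gm} for these spaces is a closed algebraic condition on the curvature.

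-- Does every closed manifold carry a real analytic metric with real analytic orthogonal coordinates? Our metrics are flat on some open sets, and cut-off functions are used at every stage.

-- Does every manifold which admits a Lorentzian metric admit one with orthogonal coordinates?

-- Can the metric be chosen with positive sectional or Ricci curvature on $\mathbb{CP}^m$ or on $\mathbb{HP}^m$?

\end{document}
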